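\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\La}{\Lambda}\nc{\la}{\lambda}
\nc{\bbZ}{\mathbb Z}\nc{\bbQ}{\mathbb Q}\nc{\bbF}{\mathbb F}
\nc{\bbA}{\mathbb A}\nc{\bbP}{\mathbb P}\nc{\bbB}{\mathbb B}\nc{\bbG}{\mathbb G}
\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}\nc{\cD}{\mathcal D}\nc{\cE}{\mathcal E}
\nc{\cG}{\mathcal G}\nc{\cH}{\mathcal H}\nc{\cI}{\mathcal I}\nc{\cO}{\mathcal O}
\nc{\cR}{\mathcal R}\nc{\cS}{\mathcal S}\nc{\Iw}{\mathbf I}
\nc{\Hck}{\mathrm{Hck}}\nc{\Gr}{\mathrm{Gr}}\nc{\Fl}{\mathrm{Fl}}
\nc{\Sat}{\mathrm{Sat}}\nc{\Rep}{\mathrm{Rep}}\nc{\Bun}{\mathrm{Bun}}
\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\RHom}{R\!\on{Hom}}
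\nc{\cHom}{\mathcal{H}\mathit{om}}\nc{\Tot}{\on{Tot}}
\nc{\Spa}{\on{Spa}}\nc{\Spd}{\on{Spd}}\nc{\RG}{R\Gamma}
\nc{\alg}{\mathrm{alg}}\nc{\dR}{\mathrm{dR}}\nc{\hG}{\widehat G}
\nc{\tbox}{\mathbin{\widetilde\boxtimes}}

\begin{document}
\title[Geometric Satake at $\ell=p$]{Hyperbolic localization and geometric Satake\\ on the Fargues--Fontaine curve at $\ell=p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the geometric Satake equivalence of Fargues--Scholze, with any number of legs, for \'etale sheaves with $p$-power torsion coefficients. As an application, we attach Hecke operators on mod $p$ sheaves on $\Bun_G$ to all representations of the dual group.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
Hyperbolic localization \cite{Br03} turns perverse sheaves on the affine Grassmannian into representations of the dual group \cite{MV07}. Richarz \cite{Ri19} established it over every base scheme on which the order of the coefficients is invertible. Fargues and Scholze \cite{FS21} carried the relative theory over to diamonds and deduced the geometric Satake equivalence on the Fargues--Fontaine curve, which underlies their geometrization of the local Langlands correspondence. They need coefficients of order prime to $p$.

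The $p$-adic Langlands program concerns the excluded case $\ell=p$. Sheaf theories for it are now available \cite{Man22,HM22,ALM24}, and \cite{ALM24} asks whether the spectral action has a counterpart there. A construction along the lines of \cite{FS21} has to start from Satake sheaves with $p$-adic coefficients. We construct these sheaves and prove the equivalence.

\subsection{Statement of results}
Let $E/\bbQ_p$ be a finite extension with residue field $\bbF_q$, and let $G/E$ be a connected reductive group. Let $\La=\bbZ/\ell^k$, where $\ell$ is \emph{any} prime.

First let $G$ be split, and let $\cG/E[[t]]$ be a parahoric group scheme. Let $C/E$ be complete and algebraically closed, and let $t$ act on $B_\dR^+$ by a generator of the kernel of $B_\dR^+\to C$. Over $\Spd C$ we have the flag variety and the Hecke stack
\[
\Fl_\cG=G(B_\dR)/\cG(B_\dR^+),\qquad \Hck=[\cG(B_\dR^+)\backslash \Fl_\cG].
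\]
Let $\Hck^\alg$ be the usual Hecke stack for $C[[t]]$. On either stack, $D_c$ denotes the category of bounded \'etale complexes with bounded support and finite stalks. A complex $A$ is \emph{perverse} if, for each orbit $O$ of dimension $d$, the restriction $A|_O$ lies in degrees $\le -d$ and $\Ext^i(\La_O,A)=0$ for $i<-d$, the Ext groups being taken on the flag variety. A regular cocharacter gives attractors $\Fl_y^+$ and repellers $\Fl_y^-$, indexed by the torus fixed points $y$. We put
\[
L_y^+A=\RG(\Fl_\cG,A\otimes\La_{\Fl_y^+}),\qquad L_y^-A=\RHom(\La_{\Fl_y^-},A).
\]

\smallskip\noindent{\bf Theorem A.} {\it i) There is an equivalence $\Phi\colon D_c(\Hck^\alg)\to D_c(\Hck)$. It preserves stalks, perversity, cohomology, and convolution of complexes of finite Tor-dimension.\\
ii) It commutes with $L_y^+$ and $L_y^-$. Braden's map $L_y^-A\to L_y^+A$ is an isomorphism for all $A\in D_c(\Hck)$.}\smallskip

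Now let $G$ be arbitrary, let $X=\mathrm{Div}^1$ be the space of degree one divisors on the Fargues--Fontaine curve of $E$, and let $I$ be a finite set. Let $\Hck^I$ and $\pi\colon\Gr^I\to X^I$ be the local Hecke stack and the Beilinson--Drinfeld Grassmannian of \cite[\S VI.1]{FS21}. The \emph{Satake category} $\Sat^I$ consists of the overconvergent \'etale complexes $A$ on $\Hck^I$, of finite Tor-dimension and with bounded support, such that:\smallskip\\
\hspace*{.6cm}(a) on each geometric fibre, $A$ has finite stalks and $A\otimes N$ is perverse for all finite $\La$-modules $N$;\\
\hspace*{.6cm}(b) the sheaf $F(A)=\bigoplus_iR^i\pi_*A$ on $X^I$ is locally constant.\smallskip

\noindent Let $\hG/\bbZ_\ell$ be the dual group, with the Galois action given by the classical Satake equivalence over $E$. This is the pinned action twisted by the cyclotomic character \cite[Appendix]{Zhu15}, as in \cite[Thm.~VI.11.1]{FS21}. Write $\Rep^I$ for the category of representations of $(\hG\rtimes W_E)^I$ on finite projective $\La$-modules, algebraic on $\hG^I$ and continuous on $W_E^I$.

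\smallskip\noindent{\bf Theorem B.} {\it i) The category $\Sat^I$ is stable under convolution, and $F$ lifts to a monoidal equivalence
\[
\Sat^I\overset{\simeq}{\longrightarrow}\Rep^I.
\]
ii) For a map $I\to I'$, the fusion functor $\Sat^I\to\Sat^{I'}$ corresponds to restriction along $(\hG\rtimes W_E)^{I'}\to(\hG\rtimes W_E)^I$.}\smallskip

The equivalences are compatible with change of $k$, so they give the theorem for $\bbZ_p$-coefficients in the limit. Let $\cS_V$ be the sheaf attached to $V$. Let $h_1,h_2$ be the projections from the global Hecke stack to $\Bun_G\times X^I$. For a bounded below complex $M$ of v-sheaves on $\Bun_G\times X^I$, put $T_VM=h_{2*}(h_1^*M\otimes\cS_V)$.

\smallskip\noindent{\bf Corollary.} {\it The operators $T_V$ are compatible with fusion. They preserve a full stable subcategory which contains all bounded overconvergent \'etale complexes, and on which there are associative isomorphisms $T_{V\otimes W}\simeq T_WT_V$. On this subcategory $T_{V^\vee}$ is left and right adjoint to $T_V$.}\smallskip

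The corollary applies to every smooth mod $p$ representation of a group $G_b(E)$, extended by zero from its stratum. For $\mathrm{GL}_n$ and a minuscule $V$ of dimension $n$, such an operator underlies Scholze's functor \cite{Sch18}. We do not claim that $T_VM$ is \'etale. Accordingly, we do not construct $L$-parameters or a spectral action at $\ell=p$.

\subsection{Earlier work and method}
For $\ell\ne p$, Theorem B is due to Fargues--Scholze \cite[Ch.~VI]{FS21}. Scholze \cite{Sch25} gives a motivic version with $p$ inverted in the coefficients, and points out that it has a Hyodo--Kato realization. Neither covers $p$-torsion sheaves, and the argument of \cite{FS21} does not adapt. The mod $p$ cohomology of a disc is infinite and grows with the base field. There is no functor $f^!$ with the usual properties on \'etale $\bbF_p$-sheaves \cite{HM22}. Finally, \cite{FS21} specializes to characteristic $p$, where perverse $\bbF_p$-sheaves do not give the dual group \cite{Ca19}.\smallskip

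\noindent{\bf Theorem A.} We stay in characteristic zero and proceed in three steps:\smallskip\\
\hspace*{.6cm}(1) Show that $\bbA^1$, and also $B_\dR^+$, is acyclic over every base for $p$-torsion sheaves.\\
\hspace*{.6cm}(2) Deform $B_\dR^+$ to a power series ring, with parameter space $B_\dR^+$ itself.\\
\hspace*{.6cm}(3) Show that the Hecke category is constant in this family, using only $\bbP^1$-fibrations.\smallskip\\
Over a field, the acyclicity of $\bbA^1$ is due to Berkovich \cite{Ber95}; see also \cite{DY24}. The family in (2) is modelled on Bando's interpolation between the Witt vector and the equal characteristic Grassmannians \cite{Ban23}. His comparison, like those of \cite[Cor.~VI.6.7]{FS21} and \cite{YZ25,BC26,Ban26}, needs $p$ to be invertible in the coefficients. The continuous complexes of \S\ref{cont} are a variant of Scholze's finitary sheaves \cite{Sch24}. Part ii) is deduced from Braden's theorem on the degenerate fibre.\smallskip

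\noindent{\bf Theorem B.} As in \cite[\S\S VI.9--10]{FS21}, we extend from the locus of distinct legs and use a Barr--Beck argument. Local acyclicity is not available. In its place we use duals for convolution, which Theorem A provides and which reduce every extension problem to one on $X^I$. The use of equivariant cohomology to identify the monoidal structure is borrowed from the classical case \cite[\S5.2]{Zhu17}.

\subsection{Plan of the paper}
Section \ref{sheaves} contains the sheaf theory. Theorem A is proved in \S\ref{degen}. Theorem B and the corollary are proved in \S\ref{satake}.

\subsection{Notation}
All v-stacks are small and live over $\overline\bbF_q$, with cardinalities bounded as in \cite[\S4]{Sch17}. Functors are derived, and pullbacks from a base are not written. Let $D_v(Y)$ be the bounded below derived $\infty$-category of v-sheaves of $\La$-modules on $Y$. We always take $f_*$ and $\cHom$ on the v-site. They then commute with every base change, because a base change is a passage to a slice. The issue is whether the result is \'etale.

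Let $D(Y)\subset D_v(Y)$ consist of the \emph{overconvergent \'etale} complexes: those whose pullback to each strictly totally disconnected $T$ comes from the profinite set $\pi_0T$. This condition is v-local \cite[Thm.~14.12]{Sch17}. A \emph{sheaf} is an object of $D(Y)$ in degree $0$. A \emph{local system} is a locally constant sheaf with finite stalks. A subsheaf $Z\subset Y$ is \emph{closed}, resp.\ \emph{locally closed}, if its pullback to each such $T$ is the preimage of a subset of $\pi_0T$ of that kind. Then $\La_Z\in D(Y)$ is the extension by zero, and $M_Z=M\otimes\La_Z$. A \emph{geometric point} is a map from $\Spa(C,\cO_C)$, with $C$ algebraically closed.

\section{Sheaves with $p$-torsion coefficients}\label{sheaves}

\subsection{Continuous complexes}\label{cont}
Call $K\in D_v(Y)$ \emph{continuous} if $\RG(-,K)$ turns cofiltered limits of affinoid perfectoid spaces over $Y$ into colimits, and takes the same value on $\Spa(C,C^+)$ and on $\Spa(C,\cO_C)$ for $C$ algebraically closed. Write $K_y$ for its value at a geometric point $y$.

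\begin{lem}\label{points}
i) Every object of $D(Y)$ is continuous.\\
ii) Let $K$ be continuous and $T\to Y$ strictly totally disconnected. Then $H^i(T,K)$ injects into $\prod_yH^i(K_y)$, where $y$ runs through the rank one points of $T$. Hence isomorphisms of continuous complexes are detected at geometric points.\\
iii) A continuous $K$ lies in $D(Y)$ if $K_y\to K_{y'}$ is an isomorphism for all maps $y'\to y$ of geometric points.\\
iv) If $f\colon Y\to Y'$ is qcqs and $0$-truncated, then $f_*$ preserves continuous complexes.
\end{lem}
\begin{proof}
Part i) is \cite[Props.~14.7--14.9]{Sch17}. The rule $W\mapsto H^i(W,K)$ on open and closed subsets of $T$ defines a sheaf on $\pi_0T$ with stalks $H^i(K_y)$. This gives ii). For iii), push $K$ forward to $\pi_0T$, pull it back, and apply ii) to the counit.

For iv), take $Y'$ affinoid and choose a hypercover of $Y$ by strictly totally disconnected spaces. Totalization commutes with filtered colimits of uniformly bounded below complexes, which gives the first condition. If $Y'=\Spa(C,C^+)$, base change to $\Spa(C,\cO_C)$ changes neither $\pi_0$ nor the rank one points of the terms of the hypercover. The proof of ii) then gives the second condition.
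\end{proof}

\begin{lem}\label{proj}
Let $f\colon Y\to Y'$ be qcqs and $0$-truncated, let $K\in D_v(Y)$, and let $M\in D(Y')$ be bounded. The map $f_*K\otimes M\to f_*(K\otimes M)$ is an isomorphism in the following two cases.\\
i) $M$ has finite Tor-dimension.\\
ii) $K\in D(Y)$ has finite Tor-dimension, $f_*K\in D(Y')$, and for some $d$ the complexes $f_*(K\otimes N)$ have geometric stalks in degrees $\le d$ for all $\La$-modules $N$.\\
In case ii), $f_*K$ has finite Tor-dimension.
\end{lem}
\begin{proof}
i) Take $Y'$ strictly totally disconnected. Then $M$ is a bounded complex of flat modules over the ring of continuous functions $\pi_0Y'\to\La$. By Lazard's theorem these are filtered colimits of finite free modules, and $f_*$ commutes with such colimits.

ii) At a geometric point the formula holds for free $\La$-modules. For a module $N$, use a free resolution cut off at length $m$. On both sides the error lies in degrees $\le d-m$, so the formula holds for $N$. Thus $f_*K$ has finite Tor-dimension, and Lemma \ref{points} applies.
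\end{proof}

\subsection{Projective and affine lines}
Let $S$ be a v-stack with a sheaf of rings $\cO^\sharp$ that is locally the structure sheaf of an untilt over $\bbQ_p$. The lines $\bbA^1$ and $\bbP^1$ are formed over $\cO^\sharp$, and bundles are v-locally trivial. We trivialize the Tate twist, which is possible locally.

Let $f\colon Y\to S$ be a $\bbP^1$-bundle and $M\in D(S)$. There is a natural triangle
\begin{equation}\label{P1}
M\longrightarrow f_*M\longrightarrow M[-2].
\end{equation}
Indeed, locally $1$ and $c_1(\cO(1))$ give a map $M\oplus M[-2]\to f_*M$. By Lemma \ref{points} it is enough to test it at geometric points. There it is an isomorphism by the proper comparison theorem \cite[Thm.~3.7.2]{Hub96} and \cite[Lem.~15.6]{Sch17}.

Call $f\colon P\to S$ \emph{acyclic} if, after any base change, $M\to f_*M$ is an isomorphism for all $M\in D(S)$. This is v-local on $S$ and stable under composition. It makes $f^*$ fully faithful.

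\begin{prop}\label{acyclic}
Let $P=\varprojlim P_m$ be a finite or infinite tower with $P_0=S$, in which each $P_{m+1}\to P_m$ is an $\cO^\sharp$-torsor. If $P\to S$ has a section, then it is acyclic.
\end{prop}
\begin{proof}
We may assume that $S$ is affinoid perfectoid and that $M$ is a sheaf killed by $\ell$. We must show $H^i(S,M)=H^i(P,M)$. We omit $M$ from the notation.

\emph{Step 1: discs.} Let $\bbB_r=\{|p^rx|\le1\}\subset\bbA^1$ over a geometric point. It is connected, $H^i(\bbB_r,\mu_\ell)=0$ for $i\ge2$, and $H^1(\bbB_r,\mu_\ell)=\cO(\bbB_r)^\times/\ell$; see \cite[\S6.1]{Ber93}. A unit on $\bbB_{r+2}$ is a constant times $1+g$, with $g(0)=0$ and $\|g\|<1$. On $\bbB_r$ we have $\|g\|<|p|^2$, so $1+g$ is an $\ell$-th power there. Hence restriction from $\bbB_{r+2}$ to $\bbB_r$ kills reduced cohomology. The shift by $2$ does not depend on the point.

\emph{Step 2: one torsor.} Let $Q$ be a spatial diamond over $S$ and $Y\to Q$ an $\cO^\sharp$-torsor. It is trivial over every affinoid perfectoid space \cite[Prop.~8.8]{Sch17}, so $Y$ is a quasi-separated locally spatial diamond \cite[Prop.~13.4]{Sch17}. For a quasi-compact open $W\subset Y$, let $K_W\in D_v(Q)$ be the cone of the map from $M$ to the pushforward of $M|_W$. Over an affinoid cover of $Q$, the opens $W$ and the discs $\bbB_r$ are cofinal in each other. By Step 1 and Lemma \ref{points} ii), each system of cohomology sheaves $\cH^i(K_W)$ is pro-zero. So each system $H^i(Q,K_W)$ is pro-zero. Hence, given $W$ and $i$, there is $W'\supset W$ such that
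\begin{equation}\label{ML}
\on{im}\big(H^i(W')\to H^i(W)\big)\subset\on{im}\big(H^i(Q)\to H^i(W)\big).
\end{equation}

\emph{Step 3: the tower.} A \emph{box} is a limit $Q=\varprojlim Q_m$ of quasi-compact opens $Q_m\subset P_m$ that contain the section. The sheaf $P$ is the filtered union of its boxes, so $\RG(P)=R\varprojlim_Q\RG(Q)$. Fix $Q$ and $i$. Construct a box $Q'\supset Q$ inductively: obtain $Q'_{m+1}$ from \eqref{ML}, applied to the torsor over $Q'_m$ and to $W=Q_{m+1}$. By induction, the image of $H^i(Q'_m)$ in $H^i(Q_m)$ comes from $H^i(S)$. By \cite[Prop.~14.9]{Sch17}, the same holds for the image of $H^i(Q')$ in $H^i(Q)$. The section splits $\RG(S)$ off each $\RG(Q)$. The complements have pro-zero cohomology, so their derived limit vanishes.
\end{proof}

\begin{lem}\label{purity}
Let $f\colon Y\to S$ be a $\bbP^1$-bundle, and let $\sigma$ be a section over a locally closed $Z\subset S$. For $M\in D(S)$ there is a natural isomorphism
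\[
f_*\cHom(\La_{\sigma Z},M)\simeq\cHom(\La_Z,M)[-2].
\]
\end{lem}
\begin{proof}
We have $f_*\La_{\sigma Z}=\La_Z$, so \eqref{P1} gives a map from left to right. It suffices to test it on global sections when $S$ is strictly totally disconnected and $Y=\bbP^1$. The sheaf $\La_Z$ is the filtered colimit of the $\La_{Z'}$, for $Z'$ compact open in $Z$. So we may assume that $Z$ is closed.

Then $\cO^{\sharp+}(Z)/p$ is a filtered colimit of direct factors of $\cO^{\sharp+}(S)/p$, so $\cO^\sharp(S)\to\cO^\sharp(Z)$ is surjective. After a finite partition of $S$, the section lands in a standard chart and therefore extends to $S$. Now $\La_{\sigma Z}=\La_{\sigma S}\otimes\La_Z$, which reduces us to $Z=S$. The complement of $\sigma S$ is an $\bbA^1$-bundle, hence acyclic. So the left side is the fibre of a retraction $f_*M\to M$ of the unit, and \eqref{P1} finishes the proof.
\end{proof}

We also use the following remark. If a sheaf of groups $H/S$ has connected geometric fibres, then it acts trivially on every sheaf on $S$, as one sees on geometric fibres. So sheaves on the classifying stack $BH$ are the same as sheaves on $S$.

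\section{Degeneration of the Hecke category}\label{degen}

\subsection{Formal discs}
\begin{dfn}
A \emph{disc} over $S$ is a v-sheaf of $E$-algebras $\cB$ with an invertible ideal $\cI$, such that $\cB=\varprojlim\cB/\cI^m$ and $\cO^\sharp=\cB/\cI$ is locally the structure sheaf of an untilt over $E$.
\end{dfn}

The main example is $B_\dR^+$ over $X$.

\begin{construction}\label{rees}
Let $\cB$ be a disc over $S$, and let $P\to S$ be the v-sheaf $\cB$ itself. It is acyclic by Proposition \ref{acyclic}. For a point $\la$ of $P$ and a local generator $\xi$ of $\cI$, put
\[
\cB_\la=\cB[[t]]/(\xi-\la t).
\]
We have $\cB_\la/t=\cO^\sharp$. If $tf=(\xi-\la t)g$, then $\xi g(0)=0$, so $t$ divides $g$; thus $t$ is a nonzerodivisor on $\cB_\la$. This ring is derived $t$-complete, hence $t$-complete. Replacing $\xi$ by $a\xi$ amounts to replacing $t$ by $at$, so the $\cB_\la$ glue to a disc over $P$. Along the sections $1$ and $0$ of $P$ it is
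\[
\cB_1=\cB,\qquad\cB_0=\textstyle\prod_{m\ge0}\cI^m/\cI^{m+1}.
\]
\end{construction}

\subsection{Flag varieties}
Locally on $S$ we can enlarge $E$ so that $G$ is split and $\mu_{\ell^k}\subset E$, and we can choose a generator $t$ of $\cI$. We call this the \emph{split situation}. In it $\cB$ is an $E[[t]]$-algebra.

Let $\cG$ be a parahoric group scheme with special fibre $\bar\cG$. Put $H=\cG(\cB)$, $\Fl_\cG=G(\cB[1/t])/H$ and $\Hck=[H\backslash\Fl_\cG]$, with structure map $\pi\colon\Fl_\cG\to S$. Let $\Iw\subset H$ be an Iwahori subgroup, $\Fl$ its flag variety, and $\rho\colon\Fl\to\Fl_\cG$ the projection. For a simple affine reflection $s$, let $\pi_s$ be the projection from $\Fl$ to the flag variety of the minimal parahoric $\Iw_s$.

The map $H\to\bar\cG(\cO^\sharp)$ is a tower of torsors under vector groups, since $\cG$ is smooth. So it is acyclic, and $H$ has connected geometric fibres. The sheaf $H/\Iw$ is the flag variety of the reductive quotient of $\bar\cG$. Hence $\rho$ is proper and $\pi_s$ is a $\bbP^1$-bundle.

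On $\Spa(C,C^+)$ the ring $\cB$ does not depend on $C^+$. By Cohen's theorem it is isomorphic to $C^\sharp[[t]]$ as an $E[[t]]$-algebra. All statements about points are therefore the classical ones. In particular we have the \emph{cells} $\Fl_w$, indexed by the extended affine Weyl group, and their images, the cells of $\Fl_\cG$. An \emph{orbit} means an $H$-orbit.

\begin{lem}\label{cells}
i) Cells are locally closed. The union of the cells below a given one in the Bruhat order is closed, and is proper over $S$.\\
ii) If $w$ is minimal in its coset for $\cG$, then $\rho$ maps $\Fl_w$ isomorphically onto a cell. If $ws>w$, then $\pi_s^{-1}\pi_s\Fl_w=\Fl_w\sqcup\Fl_{ws}$. Each cell is an iterated $\bbA^1$-bundle over $S$.\\
iii) An $H$-equivariant sheaf on an orbit is pulled back from $S$.
\end{lem}
\begin{proof}
For a section of $t^{-m}\cB$, the condition of lying in $\cB$ is an iterated vanishing condition on sections of $\cO^\sharp$, so it is closed. Since $\cG$ is affine, $H$ is closed in $G(\cB[1/t])$, and $\pi$ is separated. The Bott--Samelson spaces $\Iw_{s_1}\times^\Iw\dots\times^\Iw\Iw_{s_m}/\Iw$ are iterated $\bbP^1$-bundles. So their maps to $\Fl_\cG$ are proper, and taking images of their translates by elements of length zero gives i).

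A proper map that is surjective on points is a v-cover, and it is an isomorphism if it is bijective on points \cite[Lems.~12.5, 12.11]{Sch17}. This gives ii), and it identifies $\Fl_w$ with the open cell of the Bott--Samelson space of a reduced word.

Lift the coordinates of this open cell from $\cO^\sharp$ to $\cB$ and multiply the corresponding affine root elements. This shows that $\Iw\to\Fl_w$ is a v-cover. If $w$ is minimal in its double coset and $O$ is its orbit, then $H\times^\Iw\Fl_w\to O$ is proper and surjective. So $H\to O$ is a v-cover. The stabilizer is the group of $\cB$-points of a smooth Bruhat--Tits group scheme with connected fibres \cite[\S4.6]{BT84}, because both are closed subsheaves with the same points. It has connected geometric fibres, and iii) follows.
\end{proof}

\subsection{Cellular complexes}
Let $\cC\subset D(\Fl_\cG)$ be the stable subcategory generated by the sheaves $\La_Z$, for $Z$ a cell. For $x$ in the extended affine Weyl group, let $x\cC$ be its translate under a lift of $x$. The twisted product $\Fl_\cG\widetilde\times\Fl_\cG$ is partitioned into cells $\Fl_w\widetilde\times\Fl_{w'}$, with $w$ and $w'$ minimal in their cosets. Let $m$ be its multiplication map, so that $A*B=m_*(A\tbox B)$.

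\begin{prop}\label{cellular}
Let $M\in D(S)$.\\
i) For $A\in x\cC$ and $B\in\cC$, put
\[
H^+(A,B;M)=\pi_*(A\otimes B\otimes M),\qquad H^-(A,B;M)=\pi_*\cHom(A,B\otimes M).
\]
Then $H^\pm(A,B;\La)$ lies in the stable subcategory of $D(S)$ generated by $\La$, and the natural map $H^\pm(A,B;\La)\otimes M\to H^\pm(A,B;M)$ is an isomorphism.\\
ii) If $Z$ is a cell of the twisted product, then $m_*\La_Z\in\cC$ and $m_*M_Z=m_*\La_Z\otimes M$.
\end{prop}
\begin{proof}
First let $H=\Iw$. Put $\Delta_w=\La_{\Fl_w}$ and $\theta_s=\pi_s^*\pi_{s*}$. If $ws>w$, then $\theta_s\Delta_w$ is an extension of $\Delta_w$ by $\Delta_{ws}$. Moreover $\pi_{s*}\Delta_{ws}=\pi_{s*}\Delta_w[-2]$, by \eqref{P1}. The same formulas hold with coefficients in any complex on the target of $\pi_s$. So $\theta_s$ preserves $\cC$ and $x\cC$, and it commutes there with $-\otimes M$. By induction on length, $\cC$ is generated by the complexes $\theta_{s_j}\cdots\theta_{s_1}\Delta_\omega$, with $\omega$ of length zero.

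We prove i) for such a $B$ by induction on $j$, for all $A$ at once. If $j=0$, then $B$ is supported on a section. The two complexes are $A_\omega\otimes M$ and $\cHom(A_\omega,M)$, where the restriction $A_\omega$ is generated by $\La$, since the section lies in one translated cell.

Now let $B=\theta_sB'$. The projection formula gives $H^+(A,B;M)=H^+(\theta_sA,B';M)$. The category $x\cC$ is generated by the complexes $A_w=x\Delta_w$ and $\theta_sA_w$ with $ws>w$. Apply Lemma \ref{purity} to $\pi_s$ and to the complex $\pi_{s*}B'\otimes M$. By adjunction we get
\[
H^-(A_w,B;M)=H^-(\theta_sA_w,B';M)[-2].
\]
By \eqref{P1} and adjunction, $H^-(\theta_sA_w,B;M)$ is an extension of $H^-(\theta_sA_w,B';M)[-2]$ by $H^-(\theta_sA_w,B';M)$. All these identifications are compatible with the natural maps in the statement, and the induction is complete.

For general $\cG$, the formulas above show that $\rho_*$ preserves $\cC$ and commutes there with $-\otimes M$. The category $\cC$ is generated by the $\rho_*\Delta_w$. Since $\rho^*$ preserves $x\cC$, part i) follows by adjunction and the projection formula.

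In ii), the cell $Z$ is the open cell of the Bott--Samelson space of a concatenated word. Its complement there is the union of the spaces attached to proper subwords. So $m_*M_Z$ is a finite iterated extension of shifts of complexes $\rho_*\theta_{s_j}\cdots\theta_{s_1}(\Delta_\omega\otimes M)$.
\end{proof}

\subsection{Proof of Theorem A i)}
Let $\cB$ be a disc over $S$. We allow either the split situation with any $\cG$, or any $G$ with $H=G(\cB)$. Let $\Hck_P$ be the Hecke stack of Construction \ref{rees}, and let $\Hck_0$, $\Hck_1$ be its restrictions to the two sections. On each of them, $D_c$ consists of the bounded complexes with bounded support whose cohomology sheaves are, v-locally \emph{on $S$}, constant and finite along every orbit. If $S=\Spd C$, this agrees on $\Hck_1$ with the definition in the introduction, by Lemma \ref{cells} iii).

\begin{thm}\label{homotopy}
The restriction functors
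\[
D_c(\Hck_0)\longleftarrow D_c(\Hck_P)\longrightarrow D_c(\Hck_1)
\]
are equivalences. They preserve stalks, the sheaves $R^i\pi_*$, perversity on geometric fibres, and convolution of complexes of finite Tor-dimension. In the split situation, restriction is also an equivalence for non-equivariant complexes constructible along the cells.
\end{thm}
\begin{proof}
The categories satisfy v-descent in $S$, so we may work in the split situation. Locally they are generated by the sheaves $N_O$, with $N$ a finite $\La$-module and $O$ an orbit. It is therefore enough to prove full faithfulness on two such sheaves $A$ and $B$.

Let $K\in D_v(BH)$ be the pushforward of $\cHom(A,B)$ to the classifying stack over $P$. Suppose first that $A=\La_O$. Apply Proposition \ref{cellular} over the base $P$. As $P\to S$ is acyclic, $K|_P$ is pulled back from $D(S)$. For $A=N_O$, resolve $N$ by finite free modules; we find that every cohomology sheaf of $K|_P$ is pulled back from $S$. The same argument applies to cells, and it proves the non-equivariant assertion.

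The group $H$ acts trivially on these cohomology sheaves. So it remains to see that $\RG(BH,L)$ is unchanged by restriction to a section, for a sheaf $L$ on $S$. The maps $H^j\to\bar\cG(\cO^\sharp)^j\times_SP\to\bar\cG(\cO^\sharp)^j$ are acyclic. Hence
\begin{equation}\label{BH}
\RG(BH,L)=\Tot\RG(H^\bullet,L)=\Tot\RG(\bar\cG(\cO^\sharp)^\bullet,L),
\end{equation}
and the same formula holds over either section. This proves the equivalences.

The sheaves $R^i\pi_*A$ and $R^i\pi_*\cHom(\La_O,A)$ on $P$ come from $S$, so their two restrictions are canonically isomorphic. Convolution preserves constructible complexes of finite Tor-dimension, by Proposition \ref{cellular} ii) and Lemmas \ref{proj} and \ref{cells} iii). It commutes with restriction by base change.
\end{proof}

Now let $S=\Spd C$ and $\cB=B_\dR^+$, so that $\cB_0=\cO^\sharp[[t]]$. The diamond of a classical Schubert variety maps to its counterpart for $\cB_0$ by a proper map that is bijective on points, so the two agree. Analytification gives a functor $D_c(\Hck^\alg)\to D_c(\Hck_0)$. It commutes with pullback and tensor product. By Lemma \ref{points} and \cite[Thm.~3.7.2]{Hub96} it commutes with proper pushforward.

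Since $C$ has characteristic zero, analytification preserves the cohomology of constructible sheaves on all varieties over $C$, also for $\ell=p$; see \cite{Ber95} or \cite[Thm.~3.8.1]{Hub96}. So it preserves $\RHom(\La_Z,B)$ for every locally closed subvariety $Z$ of a Schubert variety, and it preserves the cohomology of $\bar\cG^j$. The argument leading to \eqref{BH} shows that it is fully faithful, with or without equivariance. Its image contains the generators. Composing with Theorem \ref{homotopy} gives $\Phi$. \qed

\subsection{Proof of Theorem A ii)}
Let $Y$ be a finite union of Schubert varieties containing the support of $A$. The attractor $\Fl_y^+$ is the orbit of $y$ under the loop group of a maximal unipotent subgroup. For sufficiently dominant $\eta$, the orbits $t^{-\eta}\Iw t^\eta y$ increase and exhaust it. Hence $\Fl_y^+\cap Y$ is the intersection of $Y$ with a translated cell, and the same holds for $\Fl_y^-\cap Y$. These are statements about points, so they hold in the whole family over $P$.

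Extend $A$ to $\Hck_P$. By Proposition \ref{cellular} i), the complexes $\pi_*(A\otimes\La_{\Fl_y^+})$ and $\pi_*\cHom(\La_{\Fl_y^-},A)$ on $P$ are pulled back from $S$. Since $\Fl_y^+\cap\Fl_y^-=y$, Braden's map is induced by
\[
\cHom(\La_{\Fl_y^-},A)\longrightarrow\cHom(\La_y,A\otimes\La_{\Fl_y^+})\longrightarrow A\otimes\La_{\Fl_y^+}.
\]
It is defined over $P$, and so it is pulled back from $S$ as well. At $\la=0$ it is the algebraic map, by the comparison theorems just quoted. The algebraic map is an isomorphism for bounded $\bbG_m$-equivariant complexes whenever $\ell$ is invertible in the ground field (\cite{Br03}, \cite[Thm.~B]{Ri19}). Hence it is an isomorphism at $\la=1$. \qed

\section{The Satake category}\label{satake}

\subsection{Classical input}
We use the theorem of Mirkovi\'c--Vilonen \cite{MV07} in the following form. Over $\bar E$, consider perverse sheaves on the affine Grassmannian that have bounded support and are constructible along the orbits. They are uniquely equivariant for the positive loop group and for loop rotation. Total cohomology identifies them with the finitely generated $\hG$-modules. This holds over $\bbZ_\ell$, and hence over $\La$ by passing to the objects killed by $\ell^k$. Flat objects correspond to projective modules, and on them convolution corresponds to the tensor product.

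By Galois descent, a representation $V$ of $\hG\rtimes W_E$ gives a flat perverse sheaf on the algebraic Hecke stack over $E$, equivariant for loop rotation. The disc $\cB_0$ over $X$ is the twist of $\cO^\sharp[[t]]$ by the $\bbG_m$-torsor of $\cI/\cI^2$. So this sheaf pulls back to $\Hck_0$. Theorem \ref{homotopy} now gives a monoidal functor
\[
\Phi\colon\Rep^{\{1\}}\longrightarrow\Sat^{\{1\}},\qquad F(\Phi V)=V.
\]

Let $j\colon U\subset X^I$ be the locus where the legs are distinct. We need two facts about local systems:
\begin{equation}\label{drinfeld}
\text{they are the finite continuous $W_E^I$-modules, and $R^0j_{\mathrm{\acute et}*}j^*L=L$ for each local system $L$.}
\end{equation}
For coefficients $\bbF_{\ell'}$ with $\ell'\ne p$, these are \cite[Prop.~VI.9.2]{FS21} and the proof of \cite[Prop.~VI.9.3]{FS21}. Passing to commutative algebra objects, resp.\ to idempotents, gives them for locally constant sheaves of finite sets, hence for all $\La$. In particular, $U$ is dense.

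\subsection{Geometric fibres}
For $S\to X^I$, let $\cD_S$ be the category of bounded objects of $D(\Hck^I_S)$ with bounded support. Bounded parts of $\Gr^I$ are proper over $X^I$ \cite[\S VI.2]{FS21}. Write $H$ for the positive loop group over $X^I$. At a geometric point $s$ with $r$ distinct legs, $\Hck_s^I$ is a product of $r$ stacks as in \S\ref{degen}. So $H$ has connected geometric fibres, and the objects of $\cD_s$ have constant cohomology sheaves along products of orbits.

\begin{lem}\label{conv}
For $A\in\cD_S$, the complex $\pi_*A$ is bounded and overconvergent \'etale. The complexes of finite Tor-dimension form a monoidal category under convolution, which acts on $\cD_S$ from the right. For such complexes, $\pi_*$ and convolution commute with tensoring by sheaves on $S$.
\end{lem}
\begin{proof}
By Lemma \ref{points}, we may test whether $\pi_*A$ and $m_*(A\tbox B)$ are \'etale over a geometric point of $S$. There we filter by products of cells. We apply Proposition \ref{cellular} to one factor at a time, treating the others as part of the base. This shows that both complexes are \'etale, with an amplitude bounded in terms of the supports. So Lemma \ref{proj} applies. Base change and the projection formula give the remaining assertions as usual.
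\end{proof}

Let $\Sat_s\subset\cD_s$ consist of the complexes of finite Tor-dimension that satisfy (a).

\begin{lem}\label{fibre}
Total cohomology lifts to a fully faithful functor from $\Sat_s$ to representations of $\hG^r$ on finite projective $\La$-modules. It sends $\boxtimes_i\Phi V_i$ to $\boxtimes_iV_i$. There are no negative Ext groups in $\cD_s$ between objects of $\Sat_s$.
\end{lem}
\begin{proof}
Fix a bounded closed product $Y=\prod Y_i\subset\Gr_s^I$, and consider complexes on $Y$ with constant finite cohomology sheaves along products of cells $Z$. Let $\cE$ be the derived endomorphism algebra of $\bigoplus_Z\La_Z$. Proposition \ref{cellular}, applied to each factor in turn, gives
\[
\cE=\textstyle\bigotimes_i\cE_i,\qquad\RHom(\La_Z,N_{Z'})=\RHom(\La_Z,\La_{Z'})\otimes N,
\]
where $\cE_i$ is the algebra for $Y_i$. By the second formula, $\RHom(\bigoplus\La_Z,-)$ identifies our category with the category of $\cE$-modules generated by the modules $\RHom(\bigoplus\La_Z,\La_{Z'})\otimes N$, with $N$ finite.

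The same description holds for the algebraic Grassmannian of $G^r$, and the algebras $\cE_i$ agree by \S\ref{degen}. So the two categories are equivalent, compatibly with external products and with the sheaves $N_Z$, $N_O$ and $\La_Y$. The equivalence therefore preserves stalks, cohomology, constructibility along orbits, and flat perversity. The classical theorem now gives the lemma after pullback to $\Gr_s^I$.

Finally, for $A,B\in\Sat_s$, the pushforward of $\cHom(A,B)$ to $BH$ has as cohomology sheaves the non-equivariant Ext groups, with trivial action. So equivariance changes neither $\Hom$ nor the vanishing in negative degrees.
\end{proof}

In particular, $F$ is conservative on $\Sat^I$ and takes locally free values.

\begin{lem}\label{tot}
Let $A^\bullet$ be a cosimplicial diagram in $\cD_{X^I}$ whose terms lie in $\Sat^I$ and have a common bounded support. Suppose that $F(A^\bullet)$ has cohomology only in degree $0$, and that this cohomology $L$ is locally free. Then $\Tot A^\bullet\in\Sat^I$ and $F(\Tot A^\bullet)=L$.
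\end{lem}
\begin{proof}
The terms lie in degrees $\ge-d$ for a fixed $d$. So in any bounded range of degrees $\Tot A^\bullet$ agrees with a finite partial totalization. It is therefore overconvergent \'etale, and it commutes with base change and with $\pi_*$. On a geometric fibre, the equivalence in the proof of Lemma \ref{fibre} turns $A^\bullet$ into a resolution, by perverse sheaves, of the flat perverse sheaf with cohomology $L_s$. Hence the fibre of $\Tot A^\bullet$ is this sheaf. This gives (a), with uniform bounds on the Tor-amplitude. It also shows that $F(\Tot A^\bullet)\to L$ is an isomorphism.
\end{proof}

\subsection{Elementary objects}
A map $\phi\colon I\to I'$ gives a fusion functor $\phi_*\colon\Sat^I\to\Sat^{I'}$, by the formula of \cite[\S VI.9]{FS21}. One restricts along $X^{I'}\to X^I$, and then pushes forward along the closed immersion given by the modifications that are trivial away from the legs in $\phi(I)$. This operation commutes with convolution and with $F$.

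For $i\in I$, let $\Phi_iV\in\Sat^I$ be the image of $\Phi V$ under $\{i\}\subset I$. Since $\Phi$ is monoidal, $\Phi_iV$ is dualizable for convolution. An \emph{elementary object} is one of the form $L\otimes B$, where $L$ is a locally free local system and $B$ is a convolution product of objects $\Phi_iV$.

\begin{lem}\label{elem}
Elementary objects lie in $\Sat^I$. If $A$ and $B$ are elementary, then $F(A*B)$ has a natural finite filtration with associated graded $F(A)\otimes F(B)$.
\end{lem}
\begin{proof}
On a geometric fibre, a convolution product of objects $\Phi_iV$ is an external product of objects in the image of $\Phi$. This gives (a). Let $A,B\in\Sat^I$. The cohomology sheaves of $\pi_*B$ on $BH$ come from $X^I$ and are locally free. Projecting the twisted product to its first factor therefore gives a spectral sequence
\[
R^a\pi_*A\otimes R^b\pi_*B\Longrightarrow R^{a+b}\pi_*(A*B).
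\]
So $F(A*B)$ is a local system, and (b) follows by induction on the number of factors. For elementary objects both sides have the same rank, so the sequence degenerates.
\end{proof}

The next lemma is our substitute for local acyclicity.

\begin{lem}\label{hom}
Let $A\in\Sat^I$, and let $B$ be a convolution product of objects $\Phi_iV$. There is a sheaf $N$ on $X^I$ such that, for every $S\to X^I$ and every sheaf $L$ on $S$,
\[
\Ext^{<0}_{\cD_S}(A,L\otimes B)=0,\qquad\Hom_{\cD_S}(A,L\otimes B)=\Hom_S(N,L).
\]
\end{lem}
\begin{proof}
Let $e\colon BH\to\Hck^I$ be the unit, and put $K=e^*(A*B^\vee)$. We have $L\otimes B=(e_*L)*B$. By Lemma \ref{conv} and duality,
\[
\Ext^a_{\cD_S}(A,L\otimes B)=\Ext^a_{BH_S}(K,L).
\]
Take $S$ to be a geometric point and $L=\La$. The functor $\Hom(-,\La)$ is exact and faithful on $\La$-modules. So a top cohomology sheaf of $K$ in positive degree would give a nonzero negative Ext group, contradicting Lemma \ref{fibre}. Hence $K$ lies in degrees $\le0$. We take $N=\cH^0(K)$, which comes from $X^I$.
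\end{proof}

\subsection{Construction of the equivalence}
Choose a finite Galois stable set of irreducible representations of $\hG_{\bbQ_\ell}$. Intersect the span of their matrix coefficients with $\bbZ_\ell[\hG]$. This gives a Galois stable saturated subcoalgebra, free of finite rank, and such subcoalgebras exhaust $\bbZ_\ell[\hG]$. Let $R$ be the reduction of one of them modulo $\ell^k$. Order $I=\{1,\dots,n\}$, and put
\[
R_I=R^{\boxtimes I},\qquad\cR=\Phi_1R*\dots*\Phi_nR.
\]
Over $U$, the object $\cR$ is an external product. The K\"unneth formula and \eqref{drinfeld} give $F(\cR)=R_I$.

Let $\Sat_R\subset\Sat^I$ consist of the objects $A$ such that, for all geometric points $s$ of $U$, the representation $F(A)_s$ of Lemma \ref{fibre} is an $R_I$-comodule. Every $A$ lies in some $\Sat_R$. Indeed, the weights of $F(A)_s$ lie in a finite set determined by the support of $A$. The matrix coefficients of all representations with such weights restrict to Laurent polynomials of bounded degree on the big cell, so they span a finite $\La$-module.

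\begin{prop}\label{adj}
Let $A\in\Sat_R$, and let $L$ be a local system on $X^I$. The functor $F$ and the counit of $R_I$ induce a bijection
\[
\Hom(A,L\otimes\cR)\longrightarrow\Hom(F(A),L).
\]
\end{prop}
\begin{proof}
The map is defined for all sheaves $L$ on all $S\to X^I$. Let $N$ be the sheaf of Lemma \ref{hom} for $B=\cR$. By Yoneda's lemma, the map is induced by a morphism $u\colon F(A)\to N$, compatibly with base change.

Take a geometric point $s$ of $U$ and $L=\La$. By Lemma \ref{fibre} our map becomes
\[
\Hom_{\hG^I}(F(A)_s,R_I)\longrightarrow\Hom(F(A)_s,\La).
\]
This is bijective, because $F(A)_s$ is an $R_I$-comodule. Hence $u_s$ is bijective, and $u$ is an isomorphism over $U$. If $L$ is a local system, then \eqref{drinfeld} gives
\[
\Hom(N,L)=\Hom_U(N,L)=\Hom_U(F(A),L)=\Hom(F(A),L).\qedhere
\]
\end{proof}

Thus $F$, as a functor from $\Sat_R$ to locally free local systems, has the right adjoint $L\mapsto L\otimes\cR$. The associated comonad is $-\otimes R_I$ with its usual comultiplication, as one checks at a point of $U$. So $F(A)$ is an $R_I$-comodule. Its coaction is determined by the fibres over $U$, where it is the one of Lemma \ref{fibre}. It depends neither on $R$ nor on the order of $I$.

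Conversely, let $V$ be a locally free local system with a coaction of $R_I$. Consider the cobar construction
\[
V\otimes\cR\rightrightarrows V\otimes R_I\otimes\cR\ \cdots.
\]
By Lemma \ref{hom} the mapping spaces between its terms are discrete, so it is a cosimplicial diagram in $\cD_{X^I}$. Let $\cS_V$ be its totalization. After applying $F$, the diagram becomes a split resolution of $V$. Lemma \ref{tot} gives $\cS_V\in\Sat_R$ and $F(\cS_V)=V$. By Lemma \ref{hom} and Proposition \ref{adj},
\[
\Hom(A,\cS_V)=\Hom_{R_I}(F(A),V)\qquad\text{for }A\in\Sat_R.
\]
The counit of this adjunction is invertible and $F$ is conservative, so the adjunction is an equivalence. Taking the union over $R$ and using \eqref{drinfeld}, we obtain $\Sat^I\simeq\Rep^I$.

Now let $A,B\in\Sat^I$, with cobar constructions $A^\bullet$ and $B^\bullet$. The Tor-amplitudes are uniformly bounded, so $A*B=\Tot(A^\bullet*B^\bullet)$. By Lemma \ref{elem}, $F(A^\bullet*B^\bullet)$ is filtered with associated graded $F(A^\bullet)\otimes F(B^\bullet)$, which is a split resolution of $F(A)\otimes F(B)$. Lemma \ref{tot} shows that $A*B\in\Sat^I$.

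\subsection{Fusion and end of the proof of Theorem B}
The K\"unneth isomorphism over $U\subset X^2$ extends to an isomorphism $F(\Phi_1R*\Phi_2R)\simeq R\boxtimes R$. On the diagonal it gives
\[
J\colon F(\Phi R*\Phi R)\overset{\simeq}{\longrightarrow}R\otimes R.
\]
The monoidal structure of $\Phi$ gives a second isomorphism $J^\alg$, which is $\hG$-equivariant. It is transported from the isomorphism that \cite{MV07} obtains by fusion on the algebraic affine line.

\begin{lem}\label{J}
We have $J=J^\alg$.
\end{lem}
\begin{proof}
Let $C$ be the completion of $\bar E$, and put $S=\Spd C$. Let $A$ be the algebraic perverse sheaf of $R$. For $a\in H^*(\Hck^\alg,A)$, write $\bar a\in R$ for its image in the cohomology of the Grassmannian. Cup product on the twisted product gives a class $a*b\in H^*(\Hck^\alg,A*A)$. By Theorem A, we may regard all these as classes on $\Hck_S$. This identification respects the product $a*b$, since it is made from pullbacks.

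The same cup product defines a class for $\Phi_1R*\Phi_2R$ over $S\times S$. Its image is a section of $R\boxtimes R$, equal to $\bar a\otimes\bar b$ over $U$. The preimage of $U$ is dense in $S\times S$, because $S\to X$ is a $W_E$-torsor and hence open. So the equality holds everywhere, and on the diagonal it reads $J(\overline{a*b})=\bar a\otimes\bar b$. The same argument on the algebraic affine line gives $J^\alg(\overline{a*b})=\bar a\otimes\bar b$.

Both maps are compatible with change of $k$, so they define maps of finite free $\bbZ_\ell$-modules. After inverting $\ell$, the cohomology of $A$ has constant parity on each component of the Grassmannian. The spectral sequence for equivariant cohomology therefore degenerates, and the classes $\bar a$ span a sublattice of finite index. Hence the two maps agree over $\bbZ_\ell$, and so over $\La$.
\end{proof}

\begin{proof}[Proof of Theorem B]
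For ii), we must show that $\hG^{I'}$ acts on $F(\phi_*A)$ through $\hG^{I'}\to\hG^I$. Since $F(A)$ embeds into $F(F(A)\otimes\cR)$, it suffices to treat $A=\cR$. For injective $\phi$ the claim is clear on the fibres over $U$. Every map is a composite of injections and of maps that merge two elements. In the latter case, order $I$ so that the two elements are adjacent. Where no other legs collide, $\cR$ is the external product of $\Phi_1R*\Phi_2R$ with the remaining factors, and the claim is Lemma \ref{J}.

For i), it remains to make $F$ monoidal. Given $A,B\in\Sat^I$, convolve their images under the two inclusions $I\to I\sqcup I$. The result lies in $\Sat^{I\sqcup I}$, and it is $A\boxtimes B$ where the legs are distinct. By the K\"unneth formula and \eqref{drinfeld}, it corresponds to the representation $F(A)\boxtimes F(B)$. Its image under the fold map is $A*B$. So ii) gives an isomorphism of representations
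\[
F(A*B)\simeq F(A)\otimes F(B).
\]
Associativity, unitality and compatibility with the functors $\phi_*$ are identities between maps of local systems. They reduce to the corresponding properties of the K\"unneth isomorphism on the locus where the sets of legs belonging to different factors are disjoint.
\end{proof}

\subsection{Hecke operators}
\begin{proof}[Proof of the Corollary]
The map $h_2$ is proper on the support of $\cS_V$. Compatibility with fusion follows from Theorem B ii) and base change. By base change and Lemma \ref{proj} i), the complex $T_WT_VM$ is the pushforward of $M\otimes(\cS_V\tbox\cS_W)$ from the stack of two successive modifications. The projection map for $m$ and Theorem B i) give associative transformations
\[
\alpha_{V,W}(M)\colon T_{V\otimes W}M\longrightarrow T_WT_VM.
\]
Consider the full stable subcategory of those $M$ for which all the $\alpha_{V,W}(M)$ are invertible. It contains the bounded overconvergent \'etale complexes, by Lemma \ref{proj} ii), whose hypotheses were verified in the proof of Lemma \ref{conv}. Associativity says that
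\[
\alpha_{W,W'}(T_VM)\circ\alpha_{V,W\otimes W'}(M)=T_{W'}\big(\alpha_{V,W}(M)\big)\circ\alpha_{V\otimes W,W'}(M).
\]
So the subcategory is stable under $T_V$. The adjunctions come from the duality between $V$ and $V^\vee$.
\end{proof}

\end{document}
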